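# Optimal dynamic contracts and equilibria of repeated games are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of contracting with a farsighted agent whose actions are hidden. With a finite horizon, computing the principal's optimal payoff to polynomially many bits is PSPACE-complete. With an infinite horizon, comparing that payoff with a rational number is undecidable, and some finite instances have optimal contracts but no computable one. The lower bounds hold for plain repeated moral hazard, with no states and no private types. By the same method, the equilibrium payoff set of a discounted repeated game with public randomization is undecidable. Two players suffice under imperfect public monitoring, and three under perfect monitoring. Finally, achievability in stochastic games with three reachability objectives is undecidable, which settles an open problem in verification.

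## 1. Introduction

### The model

An instance of *repeated moral hazard* has finite sets of actions and outcomes. Action $a$ has a cost $c_a\ge0$ and an outcome distribution $P_a$. Some action costs zero. Outcome $o$ gives the principal a reward $r_o\ge0$. The horizon is $H\le\infty$ and the discount factor is $\delta\in(0,1]$, with $\delta<1$ if $H=\infty$. All data are rational.

The principal commits to a *contract*. In each period the contract draws a public message, whose distribution depends on past messages and outcomes. The message recommends an action and specifies payments $p_o\ge0$. The agent privately chooses $a$, and $o\sim P_a$ is observed. The agent gets $p_o-c_a$ and the principal gets $r_o-p_o$. Throughout the paper, payoffs are expected sums with weights $\delta^{t-1}$.

A contract is *incentive compatible* (IC) if the agent's continuation values are finite and obedience is optimal after every history and message. OPT is the supremum of the principal's payoff over IC contracts.

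Bollini et al. [5] study the Markov version of this model. There $\delta=1$, $H$ is finite, and the outcome is the next state of an MDP. Rewards and costs lie in $[0,1]$, and payments are capped at $B$. Repeated moral hazard is the case in which the current state is irrelevant.

### Previous results

**Contracts.** Spear and Srivastava [13] reduced repeated moral hazard to a dynamic program in one variable, the utility promised to the agent. Phelan and Townsend [12] solved it numerically using lotteries. Bollini et al. [5] give an additive $\varepsilon$-approximation in time polynomial in the instance size, $B$ and $1/\varepsilon$. Their hardness result applies only to Markovian contracts.

Gan et al. [9] give a similar approximation scheme when actions are revealed in hindsight. With observable actions and turn-taking, Zhang, Cheng and Conitzer [15] compute an optimal history-dependent commitment *exactly* in polynomial time. Hardness is known when the agent has persistent private information [16]. To our knowledge, no lower bound was known for unrestricted contracts in the model above.

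**Repeated games.** Abreu, Pearce and Stacchetti [2] characterize equilibrium payoffs as a largest fixed point, and Judd, Yeltekin and Conklin [10] give inner and outer approximations. For two players with perfect monitoring and public randomization, Abreu and Sannikov [3] prove that the pure subgame-perfect payoffs form a polygon with at most three vertices per action profile. Membership is then decidable, by applying Tarski's theorem to self-generating polygons of that size.

With three players there can be infinitely many extreme points [1]. Undecidability was known for constrained Nash equilibria of multiplayer stochastic games [14], which have states and no public randomization.

**Multi-objective stochastic games.** Achievability is undecidable for deterministic strategies [7]. For randomized strategies, decidability results cover only stopping games with two objectives [6]. Ashok et al. [4] give an approximation algorithm and call decidability the main open question.

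### New results

Call a contract *computable* if its messages are finite strings and an algorithm can do the following. Given a history of positive probability, it returns a next message of positive probability and the action that message recommends. This covers every contract run by a deterministic or randomized program.

**Theorem 1 (infinite horizon).** Fix any rational $\delta\in(0,1)$.

(a) Deciding whether $\mathrm{OPT}\ge\theta$ in repeated moral hazard is $\Pi^0_1$-complete, that is, equivalent to non-halting. This holds even for one fixed list of actions, costs and outcome distributions, with only the rewards and $\theta$ as input.

(b) There is an instance in which OPT is rational and is attained, but not by any computable contract.

**Theorem 2 (finite horizon).** Let $\delta=1$, let rewards and costs lie in $[0,1]$, and let $H$ and $k$ be given in unary. Distinguishing $\mathrm{OPT}\ge\theta$ from $\mathrm{OPT}\le\theta-2^{-k}$ is PSPACE-hard for repeated moral hazard, with no payment cap or with any integer cap $B\ge1$. In the model of [5] with such a cap, the problem is PSPACE-complete.

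So the dependence on $1/\varepsilon$ in [5] cannot be improved to a polynomial in $\log(1/\varepsilon)$ unless P = PSPACE.

**Theorem 3 (repeated games).** Fix any rational $\delta\in(0,1)$. In each setting below, it is undecidable whether a given rational vector is an equilibrium payoff of the infinite repetition of a finite game.

(a) Two players, imperfect public monitoring and perfect public equilibrium, with the game as part of the input. Strategies may be pure or mixed, with or without public randomization.

(b) One fixed three-player game with perfect monitoring and public randomization. Equilibria may be Nash or subgame perfect, pure or mixed.

(c) One fixed four-player game with perfect monitoring, mixed strategies and no public randomization. Equilibria may be Nash or subgame perfect.

By [3], three players is the minimum in (b) for pure subgame-perfect equilibria.

**Theorem 4 (multiple objectives).** There is a turn-based stopping stochastic game with three target sets for which the following is undecidable. Given $v\in\mathbb Q^3$, does the maximizer have a randomized strategy that, against every opponent, reaches each target $i$ with probability at least $v_i$?

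### The method

Lotteries make all these problems convex. This is the obstacle to simulating a machine, because a lottery can average encodings of unrelated configurations. We prove an upper bound on payoffs whose boundary contains parabolic arcs, and we encode configurations as points on those arcs. Averaging distinct points of an arc then causes a strict loss. The bound is attained at a point exactly when the machine can run forever from it.

## 2. Affine machines

A *machine* has finitely many states and one register $x\in[0,1]$. A *transition* consists of:

- a *guard*, which is a closed rational interval $I\subseteq[0,1]$;
- a rational affine map $f:I\to[0,1]$ of positive slope;
- a target state.

An *identity transition* has $I=[0,1]$ and $f(x)=x$. An *existential* state has a finite, possibly empty, list of transitions. A *universal* state has exactly two identity transitions.

A *rule* is either one transition of an existential state or the pair of transitions of a universal state. A rule of $s$ is *enabled* at the configuration $(s,x)$ if $x$ lies in its guard. It then has one or two successor configurations.

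Let $D_0=\emptyset$. Let $D_{k+1}$ be the set of configurations at which every enabled rule has a successor in $D_k$. A configuration is *alive* if it lies in no $D_k$. Since branching is finite, the alive configurations form the largest set in which each member has an enabled rule with all successors in the set.

Both constructions below use only slopes in $[1/3,3]$.

**Lemma 5.** Every nondeterministic two-counter program has a machine in which $(s,2^{-i}3^{-j})$ is alive if and only if the program has an infinite run from instruction $s$ with counters $(i,j)$. The instruction states are existential.

*Proof.* We use the standard prime-power encoding [11]. Let $\top$ be a state with an identity loop. For nonempty $Q\subseteq\{2,3\}$, create an existential state $T_Q$. It has a transition to $\top$ with guard $\{1\}$. For each $q\in Q$ it also has a loop $x\mapsto qx$ with guard $[0,1/q]$. For $x>0$, the configuration $(T_Q,x)$ is alive exactly when $1/x$ is a product of primes from $Q$.

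An increment is $x\mapsto x/2$ or $x\mapsto x/3$. A nondeterministic jump has two identity transitions. A halting instruction has none. A test-and-decrement of the first counter has two transitions:

- the identity, to a universal state leading to $T_{\{3\}}$ and to the "zero" instruction;
- $x\mapsto2x$ on $[0,1/2]$, to a universal state leading to $T_{\{2,3\}}$ and to the "nonzero" instruction.

By unique factorization, exactly the correct choice is enabled and has an alive test branch. The second counter is symmetric. ∎

**Lemma 6.** From a quantified CNF formula with $n$ variables, one can construct in polynomial time a machine and a configuration $\chi_0$ with the following properties. If the formula is true, $\chi_0$ is alive. Otherwise $\chi_0\in D_K$, where $K$ is the number of states. All reachable register values and all guard endpoints are multiples of $3^{-n}$.

*Proof.* Start at $x=0$. For each variable, choose a bit $b$ existentially or universally according to its quantifier, and apply $x\mapsto(x+2b)/3$. Then choose a clause universally and one of its literals existentially.

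Remove the digits of later variables using $x\mapsto3x$ on $[0,1/3]$ and $x\mapsto3x-2$ on $[2/3,1]$. Finally, test the literal by a transition to $\top$ guarded by the appropriate one of these two intervals. The only cycle is the loop at $\top$. ∎

## 3. From machines to contracts

Fix $\delta\in(0,1]$ and a machine with states $1,\dots,N$ and slopes in $[1/3,3]$. Define
$$
\Phi(u)=\begin{cases}8-4u&0\le u\le1,\\ (3-u)^2&1\le u\le3,\\ 0&u\ge3.\end{cases}
$$
This function is convex, differentiable, nonincreasing and 4-Lipschitz, with values in $[0,8]$. Up to a scale factor, it will be a lower bound on the welfare lost when the agent's value is $u$.

Encode a configuration as the promise
$$
\langle s,x\rangle=\frac32+\frac{2s-1+x}{4N}\in(3/2,2].
$$
In these coordinates, a rule is an interval with one or two affine successor maps, whose slopes are unchanged. Add two *free rules* with no successors, on the intervals $[0,1]$ and $[1,3/2]$.

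### 3.1 Gadget actions

Cover the interval of each rule by closed rational subintervals of length at most $\delta/200$. For each piece $J$, with left endpoint $y_0$, create a *gadget action* $a$ of cost 3. It has its own outcome set $O_a$, disjoint from all the others.

The following outcomes of $a$ are called *live*. Each carries an affine map $g_o$ on $J$. The sum in the table runs over the slopes $\alpha$ of the rule's successor maps.

| Outcome | Probability | $g_o(y)$ |
|---|---|---|
| one per successor | $1/64$ | the successor map |
| curvature | $\frac{\delta}{64}\left(1-\frac{\delta}{64}\sum\alpha^2\right)$ | $1+\frac8\delta(y-y_0)$ |
| slope | $1/64$ | $\frac12+\sigma(y-y_0)$ |

For pieces of the free rule $[0,1]$, the curvature map is the constant 1 instead. The live probabilities are positive and sum to at most $1/16$. One further *cash* outcome takes the remaining probability.

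Choose $\sigma$ so that the function
$$
\Phi(y)-\delta\sum_{o\text{ live}}P_a(o)\,\Phi(g_o(y))
$$
has derivative zero at $y_0$. Since $|\Phi'|\le4$ and $\Phi'(1/2)=-4$,
$$
|\sigma|\le\frac{16}{\delta}\left(4+\frac{24}{64}+\frac{32}{64}\right)=\frac{78}{\delta}.
$$
Hence the slope map sends $J$ into $[0,1]$. The curvature map sends $J$ into $[1,3/2]$.

The displayed function is therefore a polynomial of degree at most two on $J$. The curvature outcome was chosen to make its second derivative zero. So it is a rational constant $\ell_a$:
$$
\ell_a+\delta\sum_{o\text{ live}}P_a(o)\,\Phi(g_o(y))=\Phi(y)\qquad(y\in J).\tag{1}
$$
Since $\Phi(y)\ge1$ on $J$, we have $1/2\le\ell_a\le8$.

Define an affine map $z^a:J\to\mathbb R^{O_a}$. For live $o$, set $z^a_o(y)=\delta g_o(y)$. The cash coordinate is determined by
$$
P_a\cdot z^a(y)-3=y.\tag{2}
$$
The live coordinates lie in $[0,2]$, so the cash coordinate lies in $[3,6]$. Put
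$$
C=\{t\in\mathbb R_{\ge0}^{O_a}:t_o\le2t_{o'}\text{ for all }o,o'\},\qquad Z_a=z^a(J)+C.
$$

Add an *efficient action* $a^*$ of cost 3, with a single outcome of its own. Set $Z_{a^*}=[6,\infty)$ and $\ell_{a^*}=0$. The gadget actions and $a^*$ are the *main* actions.

### 3.2 Auxiliary actions and rewards

Add an outcome $\bot$ and a *null action* of cost zero that always produces $\bot$.

For a main action $a$, the set $Z_a$ is a rational polyhedron. Its recession cone contains the all-ones vector $\mathbf1$ in its interior. So $Z_a$ is defined by finitely many inequalities $\nu\cdot z\ge\beta$, each with $\nu\cdot\mathbf1>0$. Scale each inequality so that $|\nu_o|\le P_a(o)$ for all $o\in O_a$ and $|\beta|\le3$.

For each such inequality, add a *deviation from $a$*. It costs $3-\beta$. It produces $o\in O_a$ with probability $P_a(o)-\nu_o$, and $\bot$ with probability $\nu\cdot\mathbf1$. If each outcome $o$ is worth $z_o$ to the agent, he weakly prefers $a$ to this deviation exactly when
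$$
\nu\cdot z|_{O_a}\ge\beta+(\nu\cdot\mathbf1)z_\bot.\tag{3}
$$
The deviations and the null action are *auxiliary*. Set $\ell_a=9$ for each of them.

Now fix a starting configuration $\chi_0$, and put
$$
u_0=\langle\chi_0\rangle,\qquad\kappa=\frac1{2(3-u_0)}\in(1/3,1/2].
$$
Then $u_0$ is the unique minimizer of $u+\kappa\Phi(u)$.

Let $\pi>0$ be the least probability of $\bot$ under an auxiliary action, and take any rational $R\ge8/\pi$. Set
$$
r_\bot=0,\qquad r_o=R+3-\kappa\ell_a\quad(o\in O_a,\ a\text{ main}).
$$
Only the rewards depend on $\chi_0$.

The welfare of an action is its expected reward minus its cost. A main action has welfare $R-\kappa\ell_a$. An auxiliary action has welfare at most $(1-\pi)(R+3)\le R-9\kappa$.

For an IC contract, let $u$ be the agent's value. Define the loss over the first $m$ periods by
$$
\Lambda_m=\mathbb E\sum_{t\le m}\delta^{t-1}\ell_{a_t}.
$$
The principal's payoff is welfare minus $u$. It is therefore at most
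$$
R\sum_{t\le H}\delta^{t-1}-u-\kappa\Lambda_H,\tag{4}
$$
with equality if auxiliary actions are played with probability zero. Our threshold is
$$
\theta=R\sum_{t\le H}\delta^{t-1}-u_0-\kappa\Phi(u_0).
$$

### 3.3 Alive configurations reach the threshold

**Lemma 7.** If $\chi_0$ is alive, then for every horizon some deterministic IC contract with payments at most 6 gives the principal at least $\theta$.

*Proof.* The contract keeps a promise $y$, initially $u_0$. The promise is always in $[0,3/2]$, or the code of an alive configuration, or equal to 3.

Suppose $y\ne3$. Choose a free rule containing $y$, or an enabled rule whose successors are all alive. Recommend a gadget $a$ of that rule whose piece contains $y$. After a live outcome $o$, pay nothing and promise $g_o(y)$. After the cash outcome, pay $z^a_{\rm cash}(y)-3\delta$ and promise 3.

If $y=3$, recommend $a^*$. After its outcome, pay $6-3\delta$ and promise 3.

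After an outcome outside the recommended action's set $O_a$, pay nothing and recommend the null action from then on. If $H$ is finite, add $\delta$ times the outstanding promise to the last payment.

By (2) and boundedness, the agent's value equals the promise. The worth of the outcomes to him is a vector that lies in $Z_a$ on $O_a$ and is zero elsewhere. By (3), no deviation from $a$ is profitable. Every remaining action has its support outside $O_a$, and so yields at most $0\le y$. The one-shot deviation principle gives IC.

Telescoping (1) gives $\Lambda_H\le\Phi(u_0)$. Now apply (4), which holds with equality. ∎

### 3.4 Other configurations fall short

Consider any IC contract and condition on its first message. Let $a$ be the recommendation, $p_o$ the payments, and $u_o\ge0$ the agent's continuation values. Put
$$
z_o=p_o+\delta u_o,\qquad v=P_a\cdot z-c_a,
$$
$$
\Delta=\ell_a+\delta\sum_oP_a(o)\,\Phi(z_o/\delta)-\Phi(v).
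$$
Then $u=\mathbb Ev$ and $u_o\le z_o/\delta$.

**Lemma 8.** We always have $\Delta\ge0$ and $\ell_a\ge\Phi(v)/16$. More precisely:

1. If $a=a^*$, then $v\ge3$.
2. If $a$ is auxiliary, then $\Delta\ge1$.
3. If $a$ is a gadget, then $z|_{O_a}=z^a(y)+t$ for some $y\in J$ and $t\in C$. With $\tau=P_a\cdot t$,
$$
v=y+\tau,\qquad0\le t_o\le2\tau,\qquad\Delta\ge\tfrac12\min(\tau,1).
$$

*Proof.* For a main action, (3) and $z_\bot\ge0$ give $z|_{O_a}\in Z_a$. This proves part 1 and all of part 3 except its last inequality. Part 2 holds because $\ell_a=9$ and $\Phi\le8$.

For a gadget, the cash term vanishes, and (1) gives
$$
\Delta=\big[\Phi(y)-\Phi(y+\tau)\big]-\sum_{o\text{ live}}P_a(o)\,\delta\big[\Phi(g_o(y))-\Phi(g_o(y)+t_o/\delta)\big].
$$
By convexity and $y\le2$, the first bracket is at least $\Phi(2)-\Phi(2+\tau)\ge\min(\tau,1)$. Each term $\delta[\cdots]$ is at most $\min(4t_o,8)\le8\min(\tau,1)$. The live probabilities sum to at most $1/16$, which proves part 3.

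The opening assertions follow, since $\ell_a\ge1/2$ unless $a=a^*$. ∎

Let $\zeta=15/16$.

**Lemma 9.** Every IC contract with at least $m$ periods satisfies $\Lambda_m\ge(1-\zeta^m)\Phi(u)$.

*Proof.* The case $m=0$ is trivial. Put $\varphi=1-\zeta^{m-1}$. By induction and monotonicity of $\Phi$, the loss conditional on the first message is at least
$$
\ell_a+\varphi\delta\sum_oP_a(o)\Phi(z_o/\delta)\ \ge\ (1-\varphi)\ell_a+\varphi\Phi(v)\ \ge\ (1-\zeta^m)\Phi(v).
$$
Both inequalities use Lemma 8. Jensen's inequality finishes the proof. ∎

Now suppose $\chi_0\in D_K$. Only finitely many configurations are reachable from $\chi_0$ within $K$ steps. Choose $\rho_0\in(0,1/2]$ such that, for each of them, every rule interval either contains its code or is at distance at least $2\rho_0$ from its code. Put
$$
\rho_k=(\delta/16)^k\rho_0,\qquad
\Phi_{\chi,k}(u)=\Phi(u)+\max\{0,\ \rho_k^2-(u-\langle\chi\rangle)^2\}.
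$$
The function $\Phi_{\chi,k}$ replaces an arc of the parabola by its chord. It is therefore still convex and nonincreasing.

**Lemma 10.** Let $1\le k\le K$, and let $\chi\in D_k$ be reachable from $\chi_0$ within $K-k$ steps. Every IC contract with at least $m+k$ periods satisfies
$$
\Lambda_{m+k}\ge\Phi_{\chi,k}(u)-8\zeta^m.
$$

*Proof.* We use induction on $k$. By Jensen's inequality, it suffices to prove the bound conditional on the first message, with $v$ in place of $u$.

Applying Lemma 9 to the continuations shows that the conditional loss is at least $\Phi(v)+\Delta-8\zeta^m$. This is enough if $|v-\langle\chi\rangle|\ge\rho_k$ or $\Delta\ge\rho_k^2$.

Otherwise, Lemma 8 shows that $a$ is a gadget and $\tau<\rho_k$. Thus $|y-\langle\chi\rangle|<2\rho_k$. By the choice of $\rho_0$, the rule of $a$ is enabled at $\chi$. It therefore has a successor $\chi'\in D_{k-1}$. For $k=1$ this is impossible, which proves the base case.

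Let $o$ be the outcome for $\chi'$. Then
$$
|z_o/\delta-\langle\chi'\rangle|\le6\rho_k+2\rho_k/\delta\le\rho_{k-1}/2.
$$
For the continuation after $o$, use the induction hypothesis and monotonicity of $\Phi_{\chi',k-1}$ in place of Lemma 9. This raises the lower bound by at least
$$
\frac{\delta}{64}\cdot\frac34\rho_{k-1}^2\ge\rho_k^2.\qquad∎
$$

The convex function $u+\kappa\Phi_{\chi_0,K}(u)$ has derivative zero at $u_0$, so it is minimized there. Combining Lemma 10 with (4), for $H\ge K$ we obtain
$$
\chi_0\in D_K\quad\Longrightarrow\quad\mathrm{OPT}\le\theta-\kappa\big(\rho_K^2-8\zeta^{H-K}\big).\tag{5}
$$
Here $\zeta^\infty=0$.

## 4. Consequences

### Proof of Theorem 1(a)

By Lemma 7 and (5), $\mathrm{OPT}\ge\theta$ exactly when $\chi_0$ is alive. There is a fixed two-counter program whose non-halting problem is $\Pi^0_1$-complete [11]. Apply Lemma 5 to it. The program's input affects only the rewards and $\theta$. This proves hardness.

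For membership, let $\mathrm{OPT}_H$ be the discounted $H$-period optimum. A finite contract can be extended using a zero-cost action and no payments. An infinite contract can be truncated by paying out the agent's continuation value. Hence
$$
\mathrm{OPT}_H\le\mathrm{OPT}\le\mathrm{OPT}_H+\frac{\delta^Hr_{\max}}{1-\delta}.
$$
By Carathéodory's theorem, three messages per history suffice to preserve both parties' values. So $\mathrm{OPT}_H$ is the supremum of an explicit semialgebraic set, and Tarski's theorem lets us compare it with any rational.

Finally, $\mathrm{OPT}\ge\theta$ holds exactly when $\mathrm{OPT}_H+\delta^Hr_{\max}/(1-\delta)\ge\theta$ for every $H$. This is a $\Pi^0_1$ condition. ∎

### Proof of Theorem 1(b)

Take two disjoint computably enumerable sets that no computable set separates. Consider a program that guesses successive bits of a separating set. After the $n$th guess it runs both enumerations for $n$ steps, and it halts if some guess has been contradicted. This program has infinite runs, but no computable infinite run.

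Implement it with two counters [11] and apply Lemma 5. The initial configuration is alive. By Lemma 7, Lemma 9 and (4), $\mathrm{OPT}=\theta$ and the optimum is attained.

Call an IC contract *tight at $\chi$* if $u=\langle\chi\rangle$ and $\Lambda_\infty=\Phi(u)$. Every optimal contract is tight at $\chi_0$. Lemma 10, applied with $\chi$ as the starting configuration, shows that a contract can be tight only at an alive configuration.

Consider a contract tight at $\chi$. Equality holds throughout
$$
\Lambda_\infty\ge\mathbb E\Big[\ell_a+\delta\sum_oP_a(o)\Phi(u_o)\Big]\ge\mathbb E[\Phi(v)+\Delta]\ge\Phi(u).
$$
Since $\Phi$ is strictly convex near $u$, almost surely $v=u$ and $\Delta=0$. By Lemma 8, $a$ is a gadget with $\tau=0$ and $y=u$. So its rule is enabled at $\chi$.

Let $o$ be the outcome for a successor $\chi'$. Equality forces $\Phi(u_o)=\Phi(\langle\chi'\rangle)$, and hence $u_o=\langle\chi'\rangle$. It also forces the continuation loss to equal $\Phi(u_o)$. So the continuation is tight at $\chi'$.

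Now suppose an optimal contract is computable. Repeatedly obtain a message of positive probability, read off its rule, and supply a successor outcome. At universal states, supply the outcome leading to the next instruction. All successors of these rules are alive, so every zero test is resolved correctly and the program never halts. We have computed an infinite run, a contradiction. ∎

### Proof of Theorem 2

**Hardness.** Apply Section 3 with $\delta=1$ to the machine of Lemma 6. Each rule has at most 200 pieces. Each $Z_a$ has dimension at most five and boundedly many generators. So the instance can be constructed in polynomial time.

We may take $\rho_0=3^{-n}/(8N)$. Then $\log(1/\rho_K)$ is polynomially bounded, and a polynomially bounded $H$ satisfies $8\zeta^{H-K}\le\rho_K^2/2$. A true formula gives $\mathrm{OPT}\ge\theta$. By (5), a false formula gives $\mathrm{OPT}\le\theta-\rho_K^2/6$.

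Divide all monetary quantities by $R+3$. Rewards, costs and the payments of Lemma 7 now lie in $[0,1]$. The gap is still $2^{-\mathrm{poly}}$. Bound (5) holds with or without a payment cap.

**Membership.** We evaluate a discretized promise recursion, similar to that of [5], depth first. Use the grid of multiples of $\eta=2^{-q}$. Let $\xi=C_0H(B+1)\eta$ for a sufficiently large absolute constant $C_0$.

Set $M_{H+1}(s,0)=0$ and $M_{H+1}(s,u)=-\infty$ for $u\ne0$. For a grid promise $u\in[0,HB]$, let $M_h(s,u)$ be the maximum of
$$
\sum_{j=1}^3\lambda_j\sum_{s'}P_h(s'\mid s,a_j)\big(r_h(s,s')-p_j(s')+M_{h+1}(s',u_j(s'))\big).
$$
The maximum is over actions $a_j$ and grid-valued probabilities $\lambda_j$, payments $p_j$ and promises $u_j$. All continuation entries must be finite. Promise keeping and each one-step incentive constraint must hold up to error $\xi$. An empty maximum is $-\infty$.

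Each recursive call stores polynomially many bits, and the depth is $H$. Let $M$ be the expectation of $\max_uM_1(s,u)$ over the initial state.

Any IC contract can be reduced to three messages per history and then rounded to the grid. Rounding changes each one-step quantity by at most $\xi$. Backward induction gives $M\ge\mathrm{OPT}-H\xi$.

Conversely, the maximizers define a contract under which obedience gives the principal $M$. By backward induction, the agent's obedient value is within $H\xi$ of the initial promise. His best value exceeds that promise by at most $2H\xi$. So obedience is $\epsilon$-optimal for $\epsilon=3H\xi$.

Following [8, 5], replace each payment $p$ by $(1-\sqrt\epsilon)p+\sqrt\epsilon\,r\in[0,B]$. This adds $\sqrt\epsilon$ times the principal's old payoff to the agent's payoff. Any exact best response therefore has old principal payoff at least $M-\sqrt\epsilon$. Recommending such a response gives
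$$
\mathrm{OPT}\ge(1-\sqrt\epsilon)(M-\sqrt\epsilon)\ge M-(H+1)\sqrt\epsilon.
$$
A polynomially bounded $q$ makes $|M-\mathrm{OPT}|<2^{-k-2}$. ∎

### Proof of Theorem 3(a)

Turn the instance of Theorem 1(a) into a game. In each period the agent chooses $a$, while the principal chooses a transfer $b\in\{0,\dots,\bar b\}$, where $\bar b=\lceil7/\delta\rceil$. The public signal is $(o,b)$. The payoffs are $b-c_a$ and $r_o-b$. We claim that, for large $R$, the vector $(u_0,\theta)$ is an equilibrium payoff exactly when $\chi_0$ is alive.

Suppose $\chi_0$ is alive. At a promise $y<3$, transfer nothing, play the gadget from Lemma 7, and move to the promise $z^a_o(y)/\delta$. At a promise $y\ge3$, transfer $b=\lfloor y\rfloor-3$, play $a^*$, and move to $(y-b+3)/\delta\in[6/\delta,7/\delta)$. After a wrong transfer or an unexpected outcome, play the null action with zero transfers forever. That profile is a stage equilibrium with payoffs $(0,0)$.

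The agent obeys, as in Lemma 7. A deviation by the principal saves at most $\bar b$ and loses at least $\delta(R-1-\bar b)$, so it is unprofitable for large $R$. By (1), (2) and (4), this pure perfect public equilibrium has payoff $(u_0,\theta)$.

Conversely, every perfect public equilibrium induces a contract. The period-$t$ message consists of the current public random variable, the transfer made in period $t-1$, and a recommendation drawn from the agent's mixed action. The payment after the outcome is $\delta$ times the conditional expected transfer in period $t+1$.

From any period on, each strategy of the agent has the same value as in the game, apart from the current transfer, which he cannot affect. So the contract is IC. The principal gains, because she no longer pays the first transfer. Her equilibrium payoff is thus at most OPT, which is below $\theta$ if $\chi_0$ is not alive. ∎

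## 5. Three players with perfect monitoring

With perfect monitoring, incentives only impose coordinatewise lower bounds on a single continuation vector. We will use these bounds to cut arcs out of ruled surfaces in $\mathbb R^3$. A point inside a line segment on such a surface will be attainable only if both ends of the segment are. This supplies universal branching.

The notation of Sections 3 and 4 is no longer in force. Fix rationals $0<\delta<\lambda<1$, and put $\Theta=\delta^4/\lambda<1$. Start with the machine of Lemma 5 for a fixed program with undecidable halting problem.

### 5.1 A normal form

A *two-list machine* gives each state a low list and a high list of transitions. Its alive configurations form the largest set in which every member has, in each list, an enabled transition into the set.

Give each state $s$ rational *levels* $0<c_s^-<c_s^+$, one for each list. The *departure level* $c_\tau$ of a transition $\tau$ is the level of its list. If $\tau$ has slope $\alpha$, its *arrival level* is
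$$
c'_\tau=\frac{c_\tau}{\Theta\alpha^2}.
$$

**Lemma 11.** A machine can be converted into a two-list machine in which each arrival level lies strictly between the two levels of the target state. The original states have levels 1 and 3, and their alive configurations are unchanged.

*Proof.* At an existential state, put a copy of every transition in each list. At a universal state, put one transition in each list.

Add a state $F$. Its low list is an identity loop. Its high list consists of the loops $x\mapsto Nx-j$ on $[j/N,(j+1)/N]$ for $0\le j<N$, where $N$ is an integer with $\Theta N^2>1$. Every configuration of $F$ is alive.

Redirect each transition $\tau$ of an original state to a new buffer state of its own. Choose a rational $d\in(\Theta,3\Theta)$ different from $c'_\tau$. Choose a rational $d'>0$ so that $c'_\tau$ lies strictly between $d$ and $d'$. These are the buffer's levels.

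The buffer's list at level $d$ is an identity transition to the old target of $\tau$. It arrives at level $d/\Theta\in(1,3)$. The list at level $d'$ is an identity transition to $F$. So a buffer configuration is alive exactly when the corresponding configuration of the old target is.

Finally, give $F$ the levels $\epsilon$ and $1/\epsilon$. For small $\epsilon$, all arrival levels at $F$ lie strictly between them. This includes the arrival levels $\epsilon/\Theta$ and $1/(\epsilon\Theta N^2)$ of its loops. ∎

### 5.2 Nodes and edges

For the states $s$ and transitions $\tau$ of this machine, choose distinct rationals such that
$$
\lambda<m_\tau<m_s<1\qquad\text{for all }\tau,s.
$$
Create a *node* for each state. Create three more nodes $\tau1,\tau2,\tau3$ for each transition $\tau:s\to s'$ with map $f$. To each node $e$ attach the function
$$
S_e(v,x)=q_e(x)-n_e(x)\cdot v\qquad(v\in\mathbb R^3,\ x\in\mathbb R),
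$$
given by the following table. The small rational $\eta>0$ is chosen below.

| $e$ | $n_e(x)$ | $q_e(x)$ |
|---|---|---|
| $s$ | $(1+\eta x,\ 1,\ m_s-\eta x^2)$ | $0$ |
| $\tau1$ | $(\lambda+\lambda\eta f^{-1}(x),\ \lambda,\ m_\tau-\eta x)$ | $\delta^3c'_\tau x^2$ |
| $\tau2$ | $(1+\eta x,\ \lambda,\ m_\tau-\eta x)$ | $\delta^2c'_\tau x^2$ |
| $\tau3$ | $(1+\eta x,\ 1,\ m_\tau-\eta x)$ | $\delta c'_\tau x^2$ |

The *level* of $v$ at $e$ is the coefficient of $x^2$ in $S_e(v,x)$. It equals $\eta v_3$ at a state node and is a positive constant at the other nodes.

Each transition gives four *edges*,
$$
s\to\tau1\to\tau2\to\tau3\to s',
$$
of *types* $3,1,2,3$ respectively. The first edge inherits the guard and map of $\tau$, and has *factor* $\kappa=\delta/\lambda$. The other three have guard $[0,1]$, the identity map and factor $\kappa=\delta$.

Consider an edge $e\to e'$ of type $i$ with map $f$. The table gives
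$$
\delta\,n_{e,j}(x)=\kappa\,n_{e',j}(f(x))\qquad(j\ne i).\tag{6}
$$
At either end of the edge, the two coordinates of $n$ other than $i$ are linearly independent affine functions of $x$. Define
$$
L_e(x)=\{v:S_e(v,x)=\partial_xS_e(v,x)=0\}.
$$
By this independence, $L_e(x)$ is a line. It is parametrized by $v_i$ whenever $i$ is the type of an edge incident to $e$.

At $\eta=0$, the vectors $n_e$ are constant, positive and pairwise non-parallel, with entries in $[\lambda,1]$. Let $p_e$ be positive rational approximations of the corresponding unit vectors. Take them close enough that $n_e\cdot p_e>n_e\cdot p_d$ for all $d\ne e$.

Put $X=[-1,2]$. Choose $\eta>0$ and $\bar\kappa<1$ so that the following hold for all $x,y\in X$.

- **(N1)** For all nodes $d,e$, we have $0<\delta n_d(x)\le\bar\kappa\,n_e(y)$ coordinatewise.
- **(N2)** For each edge $e\to e'$ of type $i$ and each $k\ne i$,
$$
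\frac{n_{e,i}(x)}{n_{e,k}(x)}<\frac{n_{e',i}(y)}{n_{e',k}(y)}.
$$
- **(N3)** For $d\ne e$, we have $n_e(x)\cdot(p_e-p_d)>0$.

With $\bar\kappa\in(\delta/\lambda,1)$, all three hold strictly at $\eta=0$. So they hold for small $\eta$.

### 5.3 Moves

A *move* $a$ is an edge $e\to e'$ together with two *heights* $h,h'$. Write $i,I,f,\kappa$ for the type, guard, map and factor of its edge.

Set $h'=c'_\tau/\eta$ on the last edge of each transition $\tau$, and $h'=0$ on the other edges. For $x\in I$, let $\gamma_a(x)$ be the point of $L_{e'}(f(x))$ whose $i$th coordinate is $h'$. These arcs do not depend on $h$. Let $K$ be an integer exceeding the absolute values of all their coordinates.

The first edge of $\tau$ has one move, with $h=c_\tau/\eta$. Every other edge has two moves, with $h=K$ and $h=-K$.

In every case, the level at $e$ of points with $v_i=h$ is $\kappa(f')^2$ times the level at $e'$ of points with $w_i=h'$. Consequently there is a rational vector $g_a$, with $i$th coordinate $h-\delta h'$, such that
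$$
S_e(g_a+\delta w,x)=\kappa\,S_{e'}(w,f(x))\qquad\text{for all real }x\text{ and all }w\text{ with }w_i=h'.\tag{7}
$$
Indeed, by (6) the difference of the two sides does not depend on $w$. It is affine in $x$, because the quadratic terms agree. By linear independence, the other two coordinates of $g_a$ can be chosen to cancel it.

By (7), $g_a+\delta\gamma_a(x)$ is the point of $L_e(x)$ at height $h$. Its level $c$ is positive, and
$$
S_e(g_a+\delta\gamma_a(x_0),x)=c\,(x-x_0)^2\qquad(x_0\in I).\tag{8}
$$

Let $j,k$ be the coordinates other than $i$, in either order, and put $\rho=n_{e,j}/n_{e,k}$. This is a ratio of independent positive affine functions, so it is strictly monotone on $X$.

For $x,x'\in I$, equation (8) gives $n_e(x)\cdot(\gamma_a(x)-\gamma_a(x'))\ge0$. Divide by $n_{e,k}(x)$ and add the same inequality with $x$ and $x'$ exchanged. This yields
$$
(\rho(x)-\rho(x'))\,(\gamma_{a,j}(x)-\gamma_{a,j}(x'))\ge0.\tag{9}
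$$
Let $b_a$ be the coordinatewise minimum of $\gamma_a$ over $I$. By (9), the minima occur at endpoints of $I$, so $b_a$ is rational. Note that $b_{a,i}=h'$.

### 5.4 Separating the nodes

Translate each node $e$ by $Tp_e$, for a large integer $T$. That is, replace $S_e(v,x)$ by $S_e(v-Tp_e,x)$. For each move $a$ on an edge $e\to e'$, add $Tp_{e'}$ to $b_a$ and $\gamma_a$, and add $T(p_e-\delta p_{e'})$ to $g_a$.

We keep the same notation, with heights measured before translation. Equations (6)–(9) are unaffected, and so is $S_{e'}(b_a,0)$.

By positivity and (N3), a large enough $T$ gives
$$
g_a+\delta b_a>0,\qquad S_d(0,x)>0\tag{10}
$$
for all moves $a$, nodes $d$ and $x\in X$. It also gives
$$
S_d(g_a+\delta b_a,x)>\max\{0,\ \bar\kappa\,S_{e'}(b_a,0)\}\qquad(d\ne e,\ x\in X).\tag{11}
$$

**Lemma 12.** Let $a$ be a move on $e\to e'$, and let $w\ge b_a$. For every node $d$ and every $x\in X$, there are $\kappa'\in[0,\bar\kappa]$ and $y\in X$ such that
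$$
S_d(g_a+\delta w,x)\ge\kappa'S_{e'}(w,y).
$$
The inequality is strict unless $d=e$, $x\in I$ and $w_i=b_{a,i}$. In that case $y=f(x)$ and $\kappa'>0$.

*Proof.* If $d\ne e$, then (11) and (N1) give
$$
\begin{aligned}
S_d(g_a+\delta w,x)&=S_d(g_a+\delta b_a,x)-\delta n_d(x)\cdot(w-b_a)\\
&>\bar\kappa S_{e'}(b_a,0)-\bar\kappa\,n_{e'}(0)\cdot(w-b_a)\\
&=\bar\kappa S_{e'}(w,0).
\end{aligned}
$$

Now let $d=e$. Let $x_0$ be the point of $I$ nearest to $x$, and put $y=f(x_0)$ and $w^0=\gamma_a(x_0)$.

If $x\notin I$, name $j,k$ so that $\rho(x)<\rho(x_0)$. Then $x_0$ minimizes $\rho$ on $I$, and (9) gives $w^0_j=b_{a,j}$. If $x\in I$, use either naming. Set
$$
\kappa'=\frac{\delta\,n_{e,k}(x)}{n_{e',k}(y)}\in(0,\bar\kappa],\qquad\mu=\kappa'n_{e'}(y)-\delta n_e(x).
$$
Then $\mu_k=0$, and $\mu_i>0$ by (N2). By (6),
$$
\mu_j=\delta\,n_{e,k}(x)\,(\rho(x_0)-\rho(x)).
$$
This is zero for $x\in I$ and positive otherwise.

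Since $S_{e'}(w^0,y)=0$, equation (8) gives
$$
S_e(g_a+\delta w,x)=c\,(x-x_0)^2+\kappa'S_{e'}(w,y)+\mu\cdot(w-w^0).
$$
The first and last terms are nonnegative. Both vanish only if $x\in I$ and $w_i=b_{a,i}$. ∎

### 5.5 The simulation

For an original existential state $s$, let $v(s,x)$ be the point of $L_s(x)$ at level 1. For rational $x$, this point is rational and computable.

Call a set $E\subseteq\mathbb R^3$ *decomposable* if it is bounded above and each $v\in E$ is coordinatewise at most the mean of a bounded random vector $v'$ of the following kind. Almost surely, either

- $v'=g_a+\delta w$ for a move $a$ and some $w\in E$ with $w\ge b_a$, or
- $v'=\delta w$ for some $w\in E$.

**Proposition 13.** Let $s$ be an original existential state and $x\in[0,1]$.

(i) If $v(s,x)$ lies in a decomposable set, then $(s,x)$ is alive.

(ii) There is a bounded set $W$ in which every point is a convex combination of two points of the form $g_a+\delta w$, with $w\in W$ and $w\ge b_a$. If $(s,x)$ is alive, then $v(s,x)$ is itself of this form.

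*Proof.* (i) Let $E$ be decomposable. Let $\beta$ be the infimum of $S_d(v,x)$ over all nodes $d$, all $v\in E$ and all $x\in X$. It is finite, because $E$ is bounded above and the vectors $n_d(x)$ are positive.

Suppose $\beta<0$. By Lemma 12, a vector $v'$ of the first kind has $S_d(v',x)\ge\bar\kappa\beta$. So does a vector of the second kind, because $\delta\le\bar\kappa$ and, by (10),
$$
S_d(\delta w,x)=(1-\delta)S_d(0,x)+\delta S_d(w,x)>\delta S_d(w,x).\tag{12}
$$
Since $S_d$ is affine and decreasing in $v$, we get $\beta\ge\bar\kappa\beta$, a contradiction. Hence every $S_d$ is nonnegative on $E\times X$.

Now let $v\in E\cap L_e(x)$ with $x\in[0,1]$. Then $S_e(v,x)=0$. It follows that $v=\mathbb Ev'$ and that $S_e(v',x)=0$ almost surely.

By (12) and Lemma 12, almost surely $v'=g_a+\delta w$, where $a$ leaves $e$, its guard contains $x$, $w_i=b_{a,i}$, and $S_{e'}(w,f(x))=0$. The polynomial $S_{e'}(w,\cdot)$ is nonnegative on $X$, and $f(x)$ is an interior point of $X$. So its derivative also vanishes there, and $w=\gamma_a(x)$.

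Thus $v$ is an average of points $g_a+\delta\gamma_a(x)$, where each move $a$ leaves $e$, has $x$ in its guard, and satisfies $\gamma_a(x)\in E$.

Let $G$ be the set of configurations $(s,x)$ for which $E$ contains a point of $L_s(x)$ with level in $(c_s^-,c_s^+)$. Suppose the decomposition of a point of $E\cap L_s(x)$ uses the first edge of $\tau:s\to s'$. Apply the preceding paragraph at $\tau1$, $\tau2$ and $\tau3$ in turn. We find a point of $E\cap L_{s'}(f(x))$ with level $c'_\tau$. By Lemma 11, $(s',f(x))\in G$.

The level is an affine function of the point. So a point with level strictly between $c_s^-$ and $c_s^+$ must use transitions from both lists. Every member of $G$ therefore has, in each list, an enabled transition into $G$. Hence every member of $G$ is alive.

If $v(s,x)\in E$, at least one enabled transition leads from $(s,x)$ into $G$. Since $s$ was existential, $(s,x)$ is alive.

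(ii) Let $W$ be the union of the following segments:

- for each alive $(s,x)$, the segment of $L_s(x)$ between levels $c_s^-$ and $c_s^+$;
- for each transition $\tau$ with target $s'$ and each alive $(s',x)$, the segments of $L_{\tau1}(x)$, $L_{\tau2}(x)$ and $L_{\tau3}(x)$ between the heights $\pm K$ of the outgoing moves.

This set is bounded. Each endpoint has the form $g_a+\delta\gamma_a(x)$. At a state node, we choose for $a$ the first move of a transition in the appropriate list that leads to an alive configuration.

We have $\gamma_a(x)\ge b_a$ by definition. We have $\gamma_a(x)\in W$ by the choice of $K$ or, on a last edge, by Lemma 11. Finally, if $(s,x)$ is alive, then $v(s,x)$ is one of the endpoints. ∎

### Proof of Theorem 3(b)

Each of three players either names a move or *quits*. The stage payoffs are as follows.

- If all three name $a$, the payoff vector is $g_a$.
- In every other profile, a player who names a move gets $-M$.
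- A player $i$ who quits gets $(g_a+\delta b_a)_i$ if both others name the same move $a$, and 0 otherwise.

By (10), quitting always pays at least 0. Choose $M>\delta\bar g/(1-\delta)$, where $\bar g>0$ is the largest stage payoff. The profile in which everyone quits is a stage equilibrium with payoff 0.

Suppose $(s,x)$ is alive. Start from $v(s,x)$ and use public randomization to follow the decompositions of Proposition 13(ii). At a point $g_a+\delta w$, all players name $a$ and continue from $w$. After any deviation, all quit forever.

Since $W$ is bounded, the promised payoffs are the actual payoffs. A deviator $i$ gets at most $(g_a+\delta b_a)_i\le(g_a+\delta w)_i$. So $v(s,x)$ is a pure subgame-perfect payoff.

For the converse, it suffices to show that the set $E$ of all mixed Nash payoffs is decomposable. Condition on the first public random variable, and let $\tilde v$ be the conditional payoff. It is nonnegative, because a player can quit forever. If everyone quits with probability one, then $\tilde v=\delta w$ for some $w\in E$.

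Otherwise, some player $i$ names some move $a$ with positive probability. Let $q_i$ be the probability that both others name $a$. Naming $a$ yields him $\tilde v_i\ge0$. If the others fail to match him, his total payoff is negative, by the choice of $M$. So $q_i>0$.

Thus all three players name $a$ with positive probability. The continuation payoff $w$ after $(a,a,a)$ therefore lies in $E$. For each player $i$, comparing naming $a$ with quitting forever gives
$$
q_i\,(g_a+\delta w)_i\ \ge\ \tilde v_i\ \ge\ q_i\,(g_a+\delta b_a)_i\ >\ 0.
$$
It follows that $w\ge b_a$ and $\tilde v\le g_a+\delta w$. So $E$ is decomposable.

By Proposition 13(i), if $(s,x)$ is not alive then $v(s,x)$ is not even a mixed Nash payoff. Lemma 5 completes the proof. ∎

### Proof of Theorem 3(c)

Add a fourth player who chooses a bit. His payoff is always zero, and his bit affects no one's payoff. The target vector is $(v(s,x),0)$.

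The equilibrium above needs no lottery in the first period and a two-point lottery in each later period. The fourth player is indifferent, so he can perform each lottery one period in advance.

Conversely, any equilibrium of the four-player game gives an equilibrium of the three-player game with public randomization. One simulates his bit using the next period's public random variable. ∎

## 6. Proof of Theorem 4

We use the mirror image of Section 5, with the constraint $w\le b_a$ in place of $w\ge b_a$. Take $\delta=1/2$ and make three changes:

- choose $1<m_s<m_\tau<\lambda<1/\delta$ and $\bar\kappa\in(\delta\lambda,1)$;
- reverse the inequality in (N2);
- let $b_a$ be the coordinatewise maximum of $\gamma_a$.

We still have $\Theta<1$. At $\eta=0$, the vectors $n_e$ are again pairwise non-parallel, now with entries in $[1,\lambda]$. Conditions (N1), (N3) and the reversed (N2) hold strictly there. Equations (6)–(11) follow as before.

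Lemma 12 now holds for $w\le b_a$. For $d\ne e$, (11) gives
$$
S_d(g_a+\delta w,x)\ge S_d(g_a+\delta b_a,x)>0,
$$
so we take $\kappa'=0$.

For $d=e$ and $x\notin I$, name $j,k$ so that $\rho(x)>\rho(x_0)$. Then $x_0$ maximizes $\rho$ on $I$, so $w^0_j=b_{a,j}$. Now $\mu_i<0$ and $\mu_j\le0$, with $\mu_j=0$ when $x\in I$. So $\mu\cdot(w-w^0)\ge0$, with the same equality case. The proof of Proposition 13 is unchanged.

Consider the following game. The maximizer chooses a move $a$. With probability $1-\delta$, the game stops with reward vector $g_a/(1-\delta)$. Otherwise the minimizer either stops the game with reward $b_a$ or restarts it. The game stops almost surely.

Let $E$ be the set of vectors that the maximizer can guarantee coordinatewise in expectation. This set is bounded above and downward closed.

Suppose a strategy guarantees $v$. For each first move $a$, let $w'_a\in E$ be the coordinatewise infimum, over the minimizer's strategies, of the expected reward after a restart. Put $w_a=\min(w'_a,b_a)\in E$. In any one coordinate, the minimizer can approach $w_a$ simultaneously for all $a$. Hence
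$$
v\le\mathbb E_a[g_a+\delta w_a].
$$
So $E$ is decomposable in the mirrored sense. Thus $v(s,x)\in E$ implies that $(s,x)$ is alive.

Conversely, if $(s,x)$ is alive, the maximizer follows the decompositions of Proposition 13(ii). A stop by the minimizer pays $b_a$, which is at least the outstanding promise $w$. Promises are bounded, and the game survives $n$ rounds with probability at most $\delta^n$. So this strategy guarantees $v(s,x)$.

Finally, apply an increasing affine rescaling to the thresholds and terminal rewards so that the rewards lie in $[0,1]^3$. Replace each reward $r$ by a lottery over eight sinks indexed by $\{0,1\}^3$, in which bit $i$ equals 1 with probability $r_i$. Let target $i$ consist of the sinks whose $i$th bit is 1. Expected rewards become reachability probabilities, and Lemma 5 completes the proof. ∎

## 7. Scope

The lower bounds concern exact or high-precision answers, so they are consistent with the approximation algorithms of [4, 5, 9]. The constructions use many actions. They leave open repeated moral hazard with only two actions, and perfect monitoring with three players and no public randomization.
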